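\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\l}{\langle}
\renewcommand{\r}{\rangle}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}

\title[Isometric Immersions of Positively Curved Disks]{Isometric Immersions of Positively Curved Disks and Their Boundary Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for a closed space curve to bound an isometric immersion of a given Riemannian disk of positive curvature. This answers a question of Yau in the class of immersions. The condition is a family of integral inequalities for the curvature and torsion, which takes an elementary form for curves in convex position. We also prove that every positively curved disk of total curvature less than $2\pi$ has a smooth isometric immersion into $\R^3$, with no assumption on its boundary, and that the constant $2\pi$ is sharp.
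\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a metric of positive curvature on a disk, which closed curves in $\R^3$ bound an isometric copy of it? This is Problem 26 in Yau's list \cite{yau}. Most work on it concerns the variant in which the metric is free. There Rosenberg \cite{rosenberg} found an obstruction in the self-linking number, see also Gluck and Pan \cite{gluck-pan}. Ghomi showed that strictly convex curves bound positively curved disks \cite{ghomi:convex}, and that the boundary of any such disk has four points of zero torsion \cite{ghomi:torsion}. When the metric is prescribed, the spanning surface is known to be rigid \cite{ghomi-spruck}, but to our knowledge there has been no criterion for its existence. We give one which holds for every metric and every curve.

Throughout, $M$ is an oriented closed disk with a metric $g$ of curvature $K>0$, and all objects are $\C^\infty$ up to the boundary. Let $T$, $\nu$, $k_g$ be the unit tangent, inward conormal, and geodesic curvature of $\p M$. Let $\gamma\colon\p M\to\R^3$ be a unit speed curve with curvature $\kappa$ and torsion $\tau$. We say that $\gamma$ \emph{bounds} $(M,g)$ if it extends to an isometric immersion $M\to\R^3$. Clearly this requires $\kappa>|k_g|$. In that case set
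$$
\vartheta:=\arccos(k_g/\kappa),\qquad k_n:=\kappa\sin\vartheta,\qquad \tau_g:=\pm\tau-\vartheta'.
$$
Let $E\to M$ be the bundle of positive definite symmetric bilinear forms with determinant $K$; it is a $4$-manifold. For each choice of sign, $\gamma$ determines a loop $b\colon\p M\to E$, given in the frame $(T,\nu)$ by
$$
b:=\begin{pmatrix}k_n&\tau_g\\ \tau_g&(K+\tau_g^2)/k_n\end{pmatrix}.
$$
We call a $1$-form $\alpha$ on $E$ \emph{positive} if, for every local section $B$ of $E$, the pullback of $d\alpha$ by $B$ is nonnegative at each point where $B$ satisfies the Codazzi equation. This is a pointwise algebraic condition on $d\alpha$, see Section \ref{subsec:codazzi}. It does not involve $\gamma$, and checking it does not require solving any differential equation.

\begin{thm}[Main Theorem]\label{thm:main}
The curve $\gamma$ bounds $(M,g)$ if and only if $\kappa>|k_g|$ and, for one of the two signs,
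\begin{equation}\label{eq:main}
\int_b\alpha\geq0\quad\text{for every positive $1$-form $\alpha$ on $E$.}
\end{equation}
\end{thm}

So, beyond $\kappa>|k_g|$, every obstruction in Yau's problem comes from a single application of Stokes' theorem. The simplest positive forms are affine in $B$. Each function $u$ on $M$ with $\nabla^2u\geq0$ gives one, for which \eqref{eq:main} reads
\begin{equation}\label{eq:convex}
\int_{\p M}\big(\tau_g\,\p_Tu-k_n\,\p_\nu u\big)\,ds\;\geq\;2\int_M\sqrt{K\det\nabla^2u}\;dA.
\end{equation}
For boundaries of convex graphs these inequalities suffice. Let $N$ be the principal normal of $\gamma$, and $n:=\sin\vartheta\,N\pm\cos\vartheta\,\gamma'\times N$ be the normal which a spanning surface must have. We say that $\gamma$ is in \emph{convex position} if $\kappa>|k_g|$ and $\l\gamma(p')-\gamma(p),n(p)\r>0$ for all $p\neq p'$.

\begin{thm}\label{thm:graph}
Suppose that $\int_MK<2\pi$, $\gamma$ is in convex position, and $n$ lies in an open hemisphere. Then $\gamma$ bounds $(M,g)$ with normal $n$ if and only if \eqref{eq:convex} holds for all $u$ with $\nabla^2u\geq0$. The immersion is then an embedding.
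\end{thm}

Theorem \ref{thm:ovaloid} below gives similar inequalities for all curves in convex position. For other curves our criterion does not decide whether the immersion is one-to-one.

Yau's problem also raises the question of whether any curve at all bounds $(M,g)$. This is the analogue for disks of Weyl's problem, which was solved for spheres by Nirenberg \cite{nirenberg} and Pogorelov \cite{pogorelov}. Gromov and Rokhlin \cite{gromov-rokhlin} showed that the answer can be no. Pogorelov \cite{pogorelov} and Hong \cite{hong:darboux} showed that it is yes when $k_g>0$, see \cite{han-hong}. Their hypothesis forces $\int_MK<2\pi$, and it turns out that this inequality is all that matters.

\begin{thm}\label{thm:exist}
If $\int_MK<2\pi$, then $(M,g)$ has a smooth isometric immersion into $\R^3$. Its mean curvature along $\p M$ may be taken to be any sufficiently large constant. On the other hand, for every $\delta>0$ there is a positively curved disk with $\int_MK<2\pi+\delta$ which has no smooth isometric immersion into $\R^3$.
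\end{thm}

We do not know what happens when $\int_MK=2\pi$.

The proofs treat solutions of the Gauss--Codazzi equations as pseudoholomorphic curves, a point of view due to Gromov \cite{gromov} and Labourie \cite{labourie}. In this light Theorem \ref{thm:main} is a nonintegrable counterpart of the descriptions of boundaries of complex curves by Alexander and Wermer \cite{alexander-wermer} and Harvey and Lawson \cite{harvey-lawson}. Its proof uses a nonlinear substitute for the Cauchy transform, and was suggested by Globevnik's converse to the argument principle \cite{globevnik}. Theorem \ref{thm:graph} rests on an integral formula in the style of Herglotz \cite{herglotz}. The boundary value problem in Theorem \ref{thm:exist} was studied by Hong \cite{hong:mean}, assuming that one isometric immersion is already given. The new step is an a priori estimate which needs no such immersion. It comes from the fact that a closed spherical curve shorter than $2\pi$ contains no antipodal points.

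\section{Preliminaries}

\subsection{The Gauss--Codazzi equations}\label{subsec:codazzi}
Identify $M$ conformally with the unit disk in $\CC$, so that $g=e^{2\varphi}|dz|^2$, $z=x+iy$. Elements of $E$ have the form
$$
B=e^{2\varphi}\big(H|dz|^2+\Re(q\,dz^2)\big),\qquad H:=\sqrt{K+|q|^2},
$$
with eigenvalues $\kappa_1=H+|q|$ and $\kappa_2=H-|q|$. Thus $E=M\times\CC$. Set $E_R:=\{H\leq R\}$. The Codazzi equation for a section $q(z)$ is
\begin{equation}\label{eq:codazzi}
q_{\bar z}+2\varphi_{\bar z}\,q=\big(\sqrt{K+|q|^2}\,\big)_z.
\end{equation}
Put $a:=\bar q/(2H)$, so that $|a|<1/2$. The right side equals $aq_z+\bar a\,\ol{q_{\bar z}}+K_z/(2H)$. Solving for $q_{\bar z}$ gives
\begin{equation}\label{eq:beltrami}
q_{\bar z}=\mu_1(z,q)\,q_z+\mu_2(z,q)\,\ol{q_z}+G(z,q),
\end{equation}
with smooth coefficients, where $|\mu_1|+|\mu_2|=|a|/(1-|a|)<1$. So the equation is elliptic.

A \emph{Codazzi jet} is a triple $(z,q,dq)$ which satisfies \eqref{eq:beltrami}. Forms on $E$ may be pulled back by a jet, and we identify $2$-forms on $M$ with their densities. The Codazzi jets at a point of $E$ form an affine plane, on which the quadratic part of the Jacobian $\Jac q=|q_z|^2-|q_{\bar z}|^2$ is positive definite. Hence, in a suitable complex coordinate $\xi$ on this plane, $d\alpha$ pulls back to $c_0+\Re(c_1\xi)+c_2|\xi|^2$, where the $c_j$ are linear in $d\alpha$. Positivity of $\alpha$ means that $c_0,c_2\geq0$ and $|c_1|^2\leq4c_0c_2$ everywhere.

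\begin{lem}\label{lem:bonnet}
The curve $\gamma$ bounds $(M,g)$ if and only if $\kappa>|k_g|$ and, for one of the two signs, $b$ extends to a solution of \eqref{eq:codazzi} on $M$.
\end{lem}
\begin{proof}
Let $f$ be an isometric immersion which extends $\gamma$. Choose its normal $n$ so that its second fundamental form $B$ is positive, and write $\nu$ for $df(\nu)$. Then $\gamma''=k_g\nu+B(T,T)n$. So $\kappa>|k_g|$, $B(T,T)=k_n$, and for one of the signs
\begin{equation}\label{eq:frame}
\nu=\cos\vartheta\,N\mp\sin\vartheta\,\gamma'\times N,\qquad n=\sin\vartheta\,N\pm\cos\vartheta\,\gamma'\times N.
\end{equation}
Hence $B(T,\nu)=\l\nu',n\r=\tau_g$, and $B=b$ on $\p M$. Conversely, by Bonnet's theorem a solution extending $b$ is the second fundamental form of an isometric immersion. Its Darboux frame along $\p M$ satisfies the same linear differential equations as the frame $(\gamma',\nu,n)$ defined by \eqref{eq:frame}. So after an isometry of $\R^3$ its boundary is $\gamma$.
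\end{proof}

\subsection{Elliptic systems in the plane}
Let $V$ be a complex $\C^1$ function with
\begin{equation}\label{eq:BN}
|V_{\bar z}|\leq k|V_z|+C|V|,\qquad k<1.
\end{equation}
Suppose that $V$ is defined either on $M$, or on $\CC$ and is holomorphic outside a compact set. The representation theorem of Bers and Nirenberg \cite{bers-nirenberg,AIM} states that $V=e^s\,\Phi\circ w$, where $s$ is bounded and continuous, $w$ is a quasiconformal homeomorphism of the domain, and $\Phi$ is holomorphic. On $M$ one may take $s$ to be real along $\p M$. In both cases of the next lemma $\Phi$ must be constant, which proves it.

\begin{lem}\label{lem:BN}
Let $V\not\equiv0$ be as above.
\begin{enumerate}
\item[(i)] If $V$ is defined on $\CC$ and is bounded, then it has no zeros on $\CC\cup\{\infty\}$.
\item[(ii)] If $V$ is defined on $M$ and $\Re V=0$ on $\p M$, then it has no zeros on $M$.
\end{enumerate}
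\end{lem}

Differences of smooth solutions of \eqref{eq:beltrami}, and solutions of its linearization, satisfy \eqref{eq:BN} on compact sets. We will also use the Schauder and Fredholm theory of these systems \cite{ADN}. Recall that the boundary condition which prescribes $\Re(\bar hV)$, for any nowhere zero function $h$, satisfies the complementing condition.

\subsection{The region of large mean curvature}
On $E-\{q=0\}$ the oriented principal frame $(e_1,e_2)$, corresponding to $\kappa_1>\kappa_2$, is defined up to sign. So $\omega:=\l\nabla e_1,e_2\r$ is a $1$-form there, and $d\omega=-K\,dA$. Let $\theta^1,\theta^2$ be the dual coframe, and let subscripts on $H$ and $K$ denote derivatives along $e_1$, $e_2$. Define
\begin{equation}\label{eq:beta}
\beta:=-\omega+\frac{K_1\theta^2-K_2\theta^1}{4(H^2-K)}.
\end{equation}
In this frame the Codazzi equation is
$$
(\kappa_1-\kappa_2)\,\omega=e_2(\kappa_1)\,\theta^1+e_1(\kappa_2)\,\theta^2.
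$$
Differentiating $\kappa_j^2-2H\kappa_j+K=0$ gives
$$
(\kappa_1-\kappa_2)\,d\kappa_1=2\kappa_1dH-dK,\qquad (\kappa_1-\kappa_2)\,d\kappa_2=dK-2\kappa_2dH.
$$
Since $(\kappa_1-\kappa_2)^2=4(H^2-K)$, it follows that on Codazzi jets
\begin{equation}\label{eq:beta2}
\beta=\frac{\kappa_2H_1\theta^2-\kappa_1H_2\theta^1}{2(H^2-K)},\qquad dH\wedge\beta=\frac{\kappa_2H_1^2+\kappa_1H_2^2}{2(H^2-K)}\,dA.
\end{equation}
Part (ii) of the next lemma is a form of Weyl's classical estimate.

\begin{lem}\label{lem:weyl}
There is a constant $R_0>\max\sqrt K$ such that for all $R\geq R_0$:
\begin{enumerate}
\item[(i)] Any $1$-form $\alpha$ on $E$ which is positive on $E_{R+1}$ agrees on $E_R$ with a form which is positive on all of $E$.
\item[(ii)] If a solution of \eqref{eq:codazzi} on a smooth subdisk of $M$ has $H\leq R$ on the boundary, then $H\leq R$ throughout.
\end{enumerate}
\end{lem}
\begin{proof}
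By \eqref{eq:beta}, on any jet
$$
d\beta=\left(K+\frac{\Delta K}{4(H^2-K)}-\frac{\l2H\,dH-dK,dK\r}{4(H^2-K)^2}\right)dA.
$$
Choose $R_0$ so that for $H\geq R_0$ the terms without $dH$ add up to at least $K/2$. Then there are positive continuous functions $c$, $C$ of $H\geq R_0$ such that on Codazzi jets
$$
d\beta\geq c-C|dH|^2,\qquad dH\wedge\beta\geq c|dH|^2.
$$
Let $\chi(H)$ be a smooth function which vanishes for $H\leq R$, is positive for $H>R$, and satisfies $c\chi'\geq(C+c)\chi$. Then
$$
d(\chi\beta)\geq c\chi\,(1+|dH|^2).
$$
In (ii), $\chi\beta$ vanishes on the boundary. So Stokes' theorem gives $\chi(H)\equiv0$, as claimed.

By \eqref{eq:beta} and \eqref{eq:beta2}, $\omega$, and therefore $dq$, is an affine function of $dH$ on Codazzi jets. So for $H\geq R+1$ we have $d\alpha\geq-C_1(1+|dH|^2)$, where $C_1$ is a continuous function of $H$. After multiplying $\chi$ by a positive increasing function, we may assume that $c\chi\geq C_1$ there. Then $\alpha+\chi\beta$ is the form required in (i).
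\end{proof}

\section{Proof of the Main Theorem}

We will extend \eqref{eq:beltrami} to the Riemann sphere in such a way that $b$ bounds a solution over the \emph{exterior} of $M$. The global solutions of the extended equation form a foliation. Its transverse area form gives a positive form whose integral over $b$ is negative, unless $b$ lies on a leaf.

\subsection{A foliation by solutions}
Consider an equation
\begin{equation}\label{eq:U}
U_{\bar z}=\mu_1(z,U)\,U_z+\mu_2(z,U)\,\ol{U_z}+G(z,U),
\end{equation}
whose coefficients are smooth and compactly supported in $\CC\times\CC$, with $|\mu_1|+|\mu_2|\leq k<1$. Set $\hat\CC:=\CC\cup\{\infty\}$. The following is a version of Gromov's foliation of $\S^2\times\S^2$ by pseudoholomorphic spheres \cite{gromov}.

\begin{prop}\label{prop:foliation}
For each $\zeta\in\CC$ there is a unique smooth solution $U_\zeta\colon\hat\CC\to\CC$ of \eqref{eq:U} with $U_\zeta(\infty)=\zeta$. The map $(z,\zeta)\mapsto(z,U_\zeta(z))$ is an orientation preserving diffeomorphism of $\hat\CC\times\CC$.
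\end{prop}
\begin{proof}
Let $\Omega$ be a closed disk such that the coefficients vanish for $z\notin\Omega$. Let $P$ and $Q=\p_zP$ be the Cauchy and Beurling transforms, and fix $p>2$ with $k\|Q\|_{L^p}<1$, see \cite{AIM}. Writing $U=\zeta+Ph$ with $h\in L^p(\Omega)$, the equation becomes
\begin{equation}\label{eq:h}
h-\mu_1(z,U)\,Qh-\mu_2(z,U)\,\ol{Qh}=G(z,U).
\end{equation}
For any fixed $U\in\C^0(\Omega)$ this has a unique solution $h$, which is bounded independently of $U$ and depends continuously on it. Since $P\colon L^p(\Omega)\to\C^0(\Omega)$ is compact, Schauder's theorem gives a fixed point $U_\zeta$ of $U\mapsto\zeta+Ph$. It is smooth by elliptic regularity, and $|U_\zeta-\zeta|$ is uniformly bounded. By Lemma \ref{lem:BN}(i), two solutions which agree at a point of $\hat\CC$ coincide. So $U_\zeta$ is unique, and $\zeta\mapsto U_\zeta(z)$ is injective for each $z$.

Now substitute $U=\zeta+Ph$ in \eqref{eq:h}, and linearize in $h$. The result is the sum of an invertible and a compact operator. It is injective by Lemma \ref{lem:BN}(i), since Cauchy transforms vanish at $\infty$. By the implicit function theorem and elliptic regularity, $U_\zeta(z)$ is therefore smooth in $(z,\zeta)$. Each directional derivative of $U_\zeta$ in $\zeta$ solves the linearized equation and is nonzero at $\infty$, hence everywhere. So $\zeta\mapsto U_\zeta(z)$ is a proper injective local diffeomorphism of $\CC$, and thus a diffeomorphism. It preserves orientation since it does so for $z=\infty$.
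\end{proof}

Define $\Pi\colon\hat\CC\times\CC\to\CC$ by $\Pi(z,U_\zeta(z))=\zeta$.

\begin{lem}\label{lem:jac}
For each compact set in $\CC\times\CC$ there is $c>0$ such that
$$
\Jac\Pi\geq c\,|d\Pi|^2
$$
on all jets $(z,U,dU)$ over this set which satisfy \eqref{eq:U}.
\end{lem}
\begin{proof}
On such a jet $d\Pi=\p_U\Pi\circ(dU-dU_\zeta)$, where $\zeta=\Pi(z,U)$. The first factor is invertible and preserves orientation. The second is a linear map $L$ with $|L_{\bar z}|\leq k|L_z|$, because $dU$ and $dU_\zeta$ satisfy \eqref{eq:U} at the same point.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity follows from Lemma \ref{lem:bonnet} and Stokes' theorem. Conversely, suppose that \eqref{eq:main} holds, and fix $R\geq R_0$ so that $b$ lies in $E_R$. By Lemma \ref{lem:weyl}(i),
\begin{equation}\label{eq:local}
\int_b\alpha\geq0\quad\text{whenever $\alpha$ is positive on $E_{R+1}$.}
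\end{equation}
Since \eqref{eq:beltrami} is elliptic, it determines recursively all normal derivatives of a solution from its boundary values. So by Borel's lemma $b$ extends to a section $\tilde b\colon M\to\CC$ which solves \eqref{eq:beltrami} to infinite order along $\p M$. Use $U:=q-\tilde b(z)$ as the fiber coordinate on $E$. Then $b=\p M\times\{0\}$, and the Codazzi equation takes the form \eqref{eq:U} on $M\times\CC$, with $G(z,0)$ vanishing to infinite order along $\p M$.

Extend the coefficients smoothly to $\CC\times\CC$. For $|z|\geq1$ subtract $G(z,0)$ from $G(z,U)$, which preserves smoothness. Then multiply all coefficients by a cutoff function which equals $1$ on $E_{R+1}$ and has compact support in the set where $|\mu_1|+|\mu_2|<1$. Proposition \ref{prop:foliation} applies to the new equation. This equation agrees with the Codazzi equation on $E_{R+1}$, and $U\equiv0$ solves it on $M':=\{|z|\geq1\}\cup\{\infty\}$.

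(\emph{Step 1}) We show that $b$ lies on the graph of $U_0$. Let $\lambda$ be a primitive of the area form of the $\zeta$-plane. By Lemma \ref{lem:jac}, $\Pi^*\lambda$ is positive on $E_{R+1}$. By the same lemma, the map $\Pi_0:=\Pi(\cdot,0)$ has nonnegative Jacobian on $M'$, which vanishes only where $d\Pi_0=0$. Now \eqref{eq:local} gives
$$
0\leq\int_b\Pi^*\lambda=-\int_{M'}\Jac\Pi_0\,dx\,dy.
$$
So $\Pi_0$ is constant on $M'$, and equals $\Pi_0(\infty)=0$. Thus $\Pi=0$ on $b$, as claimed.

(\emph{Step 2}) We show that the graph of $U_0$ over $M$ lies in $E_{R+1}$. Let $Z$ be the compact set of points $z\in M$ with $(z,U_0(z))\in E_{R+1}$, and suppose that $Z\neq M$. Then there is a function $\psi$ on $M$ which is positive on $Z$ and has $\int_M\psi\,dx\,dy<0$. Choose a $1$-form $\eta$ on $M$ with $d\eta=\psi\,dx\wedge dy$. On the compact set $E_{R+1}$ we have $\psi>0$ wherever $\Pi=0$. So $\psi+m|\Pi|^2\geq0$ on $E_{R+1}$ for some $m>0$. With $c$ as in Lemma \ref{lem:jac}, set
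$$
\alpha:=\eta+2m|\Pi|^2\,x\,dy+\frac{4m}{c}\,\Pi^*\lambda.
$$
On Codazzi jets over $E_{R+1}$, the coefficient of $dx\wedge dy$ in $d\alpha$ is at least
$$
\psi+2m|\Pi|^2-4m|\Pi||d\Pi|+4m|d\Pi|^2\;\geq\;\psi+m|\Pi|^2\;\geq\;0.
$$
But $\int_b\alpha=\int_{\p M}\eta<0$ by Step 1, which contradicts \eqref{eq:local}.

Thus $U_0+\tilde b$ is a solution of \eqref{eq:codazzi} on $M$ which extends $b$, and Lemma \ref{lem:bonnet} completes the proof.
\end{proof}

\section{Curves in Convex Position}

Here we prove Theorem \ref{thm:graph}, and then remove its restrictions on $n$ and on the total curvature.

\subsection{Flux}
For a symmetric $2$-tensor $S$ let $S^c:=(\tr S)g-S$. If $S,S'\geq0$, then
\begin{equation}\label{eq:amgm}
\l S^c,S'\r\geq2\sqrt{\det S\,\det S'}.
\end{equation}
When $\det S=\det S'>0$, equality holds only if $S=S'$. For a vector field $X$ along $\p M$ set
$$
\F(S,X):=-\int_{\p M}S^c(X,\nu)\,ds.
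$$
The tensor $S$ satisfies the Codazzi equation if and only if $S^c$ is divergence free, and then
\begin{equation}\label{eq:div}
\F(S,\nabla u)=\int_M\l S^c,\nabla^2u\r\,dA.
\end{equation}
The left side of \eqref{eq:convex} is $\F(b,\nabla u)$. So \eqref{eq:amgm} and \eqref{eq:div} show that \eqref{eq:convex} holds for every curve which bounds $(M,g)$ with normal $n$.

\subsection{Completion to a sphere}
An \emph{ovaloid} is a closed embedded surface of positive curvature. We use the following theorem of Ghomi \cite{ghomi:convex}. Let $A\subset\R^3$ be a compact embedded surface with boundary and positive curvature. If $A$ lies on one side of each of its tangent planes, and meets it only at the point of contact, then $A$ lies on an ovaloid.

\begin{lem}\label{lem:glue}
Let $\gamma$ be in convex position, and $\nu$, $n$ be as in \eqref{eq:frame}.
\begin{enumerate}
\item[(i)] There is an ovaloid $\Sigma$ through $\gamma$, with inward normal $n$ and second fundamental form $b$ along $\gamma$, such that replacing the disk into which $\nu$ points by $(M,g)$ yields a smooth metric.
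\item[(ii)] If $\l n,e\r>0$ for a unit vector $e$, then $\Sigma$ may be chosen symmetric about a plane orthogonal to $e$.
\item[(iii)] Any isometric immersion which spans $\gamma$ with normal $n$ embeds $M$ into an ovaloid.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the surface $\gamma(s)+t\nu(s)+w(s,t)n(s)$, where $w=O(t^2)$. On it $\gamma$ has geodesic curvature $k_g$, normal curvature $k_n$, and geodesic torsion $\tau_g$. The $j$th derivative of its Gauss curvature along the geodesics normal to $\gamma$ equals $k_n\p_t^{j+2}w$ plus terms of lower order in $t$. So, by Borel's lemma, we may choose $w$ so that this curvature agrees with $K$ to infinite order in Fermi coordinates. By the Jacobi equation, the two metrics then agree to infinite order.

A thin annulus $A$ about $\gamma$ in this surface satisfies the hypothesis of Ghomi's theorem. For nearby pairs of points this follows from positive curvature, and for the remaining pairs from convex position and compactness. This gives (i).

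For (ii), apply Ghomi's theorem to the union of $A$ and its mirror image in a plane $\l\cdot,e\r=L$, with $L$ large. Then take the Minkowski average of the resulting ovaloid and its mirror image. The average still contains $A$, since both ovaloids contain $A$ with the same normals.

For (iii), extend the immersion slightly across $\p M$, and let $A$ be a thin annulus about $\gamma$ in this extension. Attaching the outer part of an ovaloid through $A$ gives a closed immersed surface of positive curvature. This is an ovaloid by Hadamard's theorem.
\end{proof}

\subsection{The two criteria}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
It remains to show that \eqref{eq:convex} is sufficient. Let $\Sigma$ be as in Lemma \ref{lem:glue}(ii), with second fundamental form $B$. Then $\gamma$ lies in the lower half of $\Sigma$, where $\l n,e\r>0$. By the Gauss--Bonnet theorem, the disk into which $\nu$ points has total curvature $\int_MK<2\pi$. So it also lies in the lower half. Let $M_1$ be the annulus between $\gamma$ and the plane of symmetry.

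Replace this disk and its mirror image by copies of $M$. We obtain a positively curved sphere with an isometric involution. By \cite{nirenberg,pogorelov} it has an isometric embedding $\tilde f$ as an ovaloid, with inward normal $\tilde n$ and second fundamental form $\tilde B$. By the rigidity of ovaloids the involution extends to an isometry of $\R^3$. This isometry fixes a closed curve pointwise, so it is the reflection in a plane. Hence we may position $\tilde f$ so that $\tilde n$ maps $M\cup M_1$ onto the hemisphere centered at $e$. Set $u:=\l\tilde f,e\r$. On $M\cup M_1$ we have
$$
\nabla^2u=\l\tilde n,e\r\tilde B\geq0,\qquad\int_{M\cup M_1}K\l\tilde n,e\r\,dA=\pi.
$$
Along the outer boundary of $M_1$, $\nabla u$ is the outward unit conormal. In $\Sigma$ this boundary is a convex planar geodesic, so the integral of $B^c(\nabla u,\nabla u)$ along it is $2\pi$. The divergence theorem on $M_1$ and \eqref{eq:convex} now give
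\begin{align*}
\int_{M_1}\l\tilde n,e\r\l B^c,\tilde B\r\,dA&=2\pi-\F(b,\nabla u)\\
&\leq2\pi-2\int_MK\l\tilde n,e\r\,dA=\int_{M_1}\l\tilde n,e\r\,2K\,dA.
\end{align*}
By \eqref{eq:amgm}, $B=\tilde B$ on $M_1$. So after an isometry of $\R^3$, $\tilde f$ is the inclusion on $M_1$. Then $\tilde f|_M$ spans $\gamma$ with normal $n$.
\end{proof}

\begin{thm}\label{thm:ovaloid}
Let $\gamma$ be in convex position, with center of mass at the origin, and set $Y:=\l\gamma,\gamma'\r T+\l\gamma,\nu\r\nu$. Then $\gamma$ bounds an isometric embedding of $(M,g)$ with normal $n$ if and only if
$$
\F(b,\nabla u-Y)+\F(S,Y)\leq\int_M\Big(\tr S-2\sqrt{K\det(g-\nabla^2u)}\Big)dA
$$
for all $u$ with $\nabla^2u\leq g$, and all Codazzi tensors $S>0$ with $\det S\geq K$.
\end{thm}
\begin{proof}
For an ovaloid $f$ which encloses the origin, $\rho:=|f|^2/2$ satisfies $\nabla^2\rho=g-hB$, where $h>0$ is the support function. Every ovaloid through $\gamma$ with normal $n$ encloses the origin, and has $\nabla\rho=Y$ along $\gamma$. So if $\gamma$ bounds, then Lemma \ref{lem:glue}(iii), \eqref{eq:amgm}, and \eqref{eq:div} give
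\begin{gather*}
\F(b,\nabla u)\leq\int_M\Big(\tr B-2\sqrt{K\det(g-\nabla^2u)}\Big),\\
\F(b,Y)=\int_M(\tr B-2hK),\qquad\F(S,Y)\leq\int_M(\tr S-2hK).
\end{gather*}
The stated inequality follows.

Conversely, let $\Sigma$ be as in Lemma \ref{lem:glue}(i), with corresponding $B$, $\rho$, $h$. Let $M_1\subset\Sigma$ be the disk which is not replaced. Embed the sphere $M\cup M_1$ isometrically as an ovaloid enclosing the origin, with corresponding $\tilde B$, $\tilde\rho$, $\tilde h$. For $u=\tilde\rho$ and $S=\tilde B$, the right side of the inequality is $\F(\tilde B,\nabla\tilde\rho)$. Thus, by the divergence theorem on $M_1$,
$$
0\geq\F(b-\tilde B,\nabla\tilde\rho-Y)=\int_{M_1}(h+\tilde h)\big(\l B^c,\tilde B\r-2K\big)\,dA.
$$
So $B=\tilde B$ on $M_1$, and we conclude as before.
\end{proof}

\section{Existence of Isometric Immersions}

Here we prove the first part of Theorem \ref{thm:exist} by the continuity method on the disks $M_t:=\{|z|\leq t\}$. Write $\int_MK=2\pi-3\delta$, where $\delta>0$. For $R\geq R_0$, call a solution $q$ of \eqref{eq:codazzi} on $M_t$ an \emph{$R$-solution} if $H=R$ on $\p M_t$ and $q\colon\p M_t\to\CC-\{0\}$ has degree zero. By Lemma \ref{lem:weyl}(ii), such a solution has $H\leq R$ on $M_t$.

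\subsection{Rotation of the principal directions}
The only way for $R$-solutions to degenerate is for the principal directions to make a half turn along a very short boundary arc. The next lemma rules this out.

\begin{lem}\label{lem:turn}
For every sufficiently large $R$ there is $\ell>0$ such that, for all $0<t\leq1$ and every $R$-solution $q$ on $M_t$, the oscillation of $\arg q$ on any arc of $\p M_t$ of length at most $\ell$ is at most $2\pi-\delta$.
\end{lem}
\begin{proof}
Along $\p M_t$, $\nabla H$ is a nonnegative multiple of the outward conormal. So $\beta(T)\geq0$ by \eqref{eq:beta2}. By \eqref{eq:beta} this means that $\omega(T)\leq C/R^2$, where $C$ depends only on $g$. Since $q$ has degree zero, the principal frame is single valued along $\p M_t$, and extends to a frame on $M_t$. Hence $\int_{\p M_t}\omega=-\int_{M_t}K$. The lengths of the curves $\p M_t$ are bounded, so
$$
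\int_{\p M_t}|\omega(T)|\,ds\leq\int_MK+O(R^{-2}).
$$
Let $f\colon M_t\to\R^3$ be the isometric immersion determined by $q$. Then $v:=df(e_2)$ is a closed curve $\p M_t\to\S^2$, and
$$
v'=-\omega(T)\,df(e_1)+\kappa_2\,\theta^2(T)\,n,\qquad\kappa_2\leq K/R.
$$
So for large $R$ the length of $v$ is at most $2\pi-2\delta$. Consequently any two points of $v$ are within distance $\pi-\delta$ of each other in $\S^2$.

Fix such an $R$. Since $H\leq R$, the orthonormal frame $(e^{-\varphi}f_x,e^{-\varphi}f_y,n)$ has derivatives bounded in terms of $g$ and $R$. Choose $\ell$ so that it rotates by less than $\delta/2$ along any arc of length $\ell$. The angle of $v$ in this frame is $(\pi-\arg q)/2$, up to a constant. If this angle changed by $\pi-\delta/2$ between two points of such an arc, the corresponding values of $v$ would be more than $\pi-\delta$ apart, which is impossible.
\end{proof}

\subsection{The continuity method}
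Fix $R$ as in Lemma \ref{lem:turn}. Replacing $q(z)$ by $q(tz)$, we regard $R$-solutions on $M_t$ as solutions on $M$ of
\begin{equation}\label{eq:Pt}
\left\{
\begin{aligned}
&q_{\bar z}=\mu_1(tz,q)\,q_z+\mu_2(tz,q)\,\ol{q_z}+t\,G(tz,q)&&\text{on }M,\\
&|q|^2=R^2-K(tz),\qquad\deg q=0&&\text{on }\p M.
\end{aligned}
\right.
\end{equation}
They satisfy $|q|^2\leq R^2-K(tz)$ on $M$, so the equation is uniformly elliptic along them.

\begin{prop}\label{prop:compact}
The solutions of \eqref{eq:Pt} with $0<t\leq1$ are bounded in $\C^m(M)$ for every $m$.
\end{prop}
\begin{proof}
It suffices to bound $|dq|$. Indeed, the coefficients are then Lipschitz functions of $z$, and $|q|$ is bounded below in a collar of $\p M$ of definite width. In this collar $\log q$ solves a uniformly elliptic system of the same type, with prescribed real part on $\p M$. So the interior and boundary Schauder estimates bound all higher derivatives.

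Suppose then that there are solutions $q_i$, with parameters $t_i$, such that $A_i:=\max|dq_i|\to\infty$. Let $z_i$ be a point where the maximum is attained, and set $\hat q_i(w):=q_i(z_i+w/A_i)$. Then $|d\hat q_i|\leq1=|d\hat q_i(0)|$. The local estimates just described apply to $\hat q_i$. So a subsequence converges locally in $\C^1$ to a bounded nonconstant function $\hat q$, defined either on $\CC$ or on a closed half-plane. The zeroth order term of the equation disappears in the limit, so $\hat q$ is quasiregular.

By Sto\"\i low factorization and Picard's theorem \cite{AIM}, a nonconstant quasiregular map $\CC\to\hat\CC$ omits at most two values. So the domain of $\hat q$ must be a half-plane. On it $|\hat q|\leq r$, where $r^2:=\lim(R^2-K(t_iz_i))>0$. Equality holds on the boundary line, and nowhere else because $\hat q$ is an open map in the interior. By Lemma \ref{lem:turn}, the boundary values omit an arc of the circle of radius $r$. Reflecting in the line and in the circle, we obtain a nonconstant quasiregular map $\CC\to\hat\CC$ which omits this arc. This is again impossible.
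\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}, existence]
Let $I\subset[0,1]$ be the set of $t$ for which \eqref{eq:Pt} has a solution with $q(1)>0$. Then $0\in I$, with a constant solution, and $I$ is closed by Proposition \ref{prop:compact}.

To see that $I$ is open, linearize at a solution $q$ in H\"older spaces. The linearization sends $V$ to the triple consisting of the linearized equation, $\Re(\bar qV)|_{\p M}$, and $\Im V(1)$. Since $\deg q=0$, it may be deformed through elliptic boundary problems to
$$
V\longmapsto\big(V_{\bar z},\ \Re V|_{\p M},\ \Im V(1)\big),
$$
which is an isomorphism. So it has index zero. Let $V$ be in its kernel, and $q_*$ be a nowhere zero extension of $q|_{\p M}$ to $M$. Then $V/q_*$ satisfies \eqref{eq:BN}, is imaginary on $\p M$, and vanishes at $1$. So $V\equiv0$ by Lemma \ref{lem:BN}(ii). The implicit function theorem and elliptic regularity now show that $I$ is open.

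Thus $1\in I$, and Bonnet's theorem gives an isometric immersion of $M$ with mean curvature $R$ along $\p M$.
\end{proof}

\section{Examples}

The first example below completes the proof of Theorem \ref{thm:exist}. The second shows that the inequalities \eqref{eq:convex} cannot replace \eqref{eq:main} in general.

\subsection{Sharpness of the constant $2\pi$}
Labourie \cite{labourie} showed that blow-up of the mean curvature propagates along geodesics. We need a quantitative form of this in constant curvature. Let $p$ be a point of a surface in $\R^3$ with $K\equiv1$ near $p$. For $0<r\leq1/2$ let
$$
\E(p,r):=\{\xi\mid B_p(\xi,\xi)\leq r^2\kappa_2(p)\}.
$$
This ellipse in the tangent plane has semi-axes $r$ along $e_2$ and $r\kappa_2(p)$ along $e_1$. Regard it as a subset of $\S^2$ via central projection. We say that it \emph{fits} if the identification of tangent planes at $p$ extends to a local isometry from a neighborhood of the ellipse into the surface. This holds, for instance, if the closed $r$-neighborhood of $p$ has curvature $1$ and misses the boundary.

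\begin{lem}\label{lem:crease}
There is an absolute constant $C_0\geq1$ with the following property. If $\E(p,r)$ fits, and $\sigma$ is the unit speed geodesic of length $r/C_0$ issuing from $p$ in the direction $\pm e_2$, then $B(\sigma',\sigma')\leq C_0\kappa_2(p)$.
\end{lem}
\begin{proof}
On a simply connected spherical domain, Codazzi tensors have the form $\nabla^2h+hg$. So in the coordinates $\xi$ we have $\sqrt{1+|\xi|^2}\,B=D^2u$, where $u$ is convex and $\det D^2u=(1+|\xi|^2)^{-2}$. We may assume that $u$ and $du$ vanish at $0$. Let $L:=\operatorname{diag}(r\kappa_2(p),r)$, and set $v(\xi):=u(L\xi)/(r^2\kappa_2(p))$ on the unit disk. Then
$$
D^2v(0)=\mathrm{Id},\qquad\det D^2v=(1+|L\xi|^2)^{-2}.
$$
Let $a:=\min_{|\xi|=1}v$. The section $\Omega:=\{v<a\}$ has diameter between $1$ and $2$, and area comparable to $a$. By John's lemma there is an affine map $\Lambda$ such that $\Lambda^{-1}(\Omega)$ is comparable to the unit disk. Pogorelov's interior estimate bounds the Hessian of $(v\circ\Lambda)/a$ above and below by absolute constants on the set where $v\circ\Lambda<a/2$; see \cite{figalli} for these facts.

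Evaluating at the minimum point, we see that the singular values of $d\Lambda$ are comparable to $\sqrt a$. In view of the diameter of $\Omega$, $a$ is then comparable to $1$. So $D^2v\leq C$ on $\{v<a/2\}$, and this set therefore contains a disk of definite radius about $0$. Restricting to the $e_2$-axis proves the lemma.
\end{proof}

At the end point of $\sigma$ we have $\kappa_2\leq C_0\kappa_2(p)$. The angle $\theta$ between $\sigma'$ and $e_2$ there satisfies $\kappa_1\sin^2\theta\leq C_0\kappa_2(p)$, so $|\sin\theta|\leq C_0\kappa_2(p)$. Call $\sigma$ a \emph{step of radius $r$}. From its end point we may take another step, in whichever of the directions $\pm e_2$ is closer to $\sigma'$, and so on. Thus:
\begin{itemize}
\item[$(*)$] Suppose that $\kappa_2(p)\to0$ along a sequence of surfaces, and that we take a fixed number of steps whose ellipses fit. Then the exterior angles of the resulting broken geodesic tend to $0$, and so does its total curvature in $\R^3$. Hence the ratio of the distance between its end points to its length tends to $1$, both in $\R^3$ and in the surface.
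\end{itemize}

\begin{example}[A thin tube with a flap]
Fix $0<\delta<1/100$, and let $\epsilon\ll\delta$. Let $x$, $y$ be longitude and latitude on $\S^2$. The \emph{tube} is the surface
$$
dy^2+\cos^2y\,dx^2,\qquad x\in\R/\epsilon\mathbf Z,\quad-\pi/2\leq y<0,
$$
with its cone point rounded off within $\{y<-1\}$, keeping $K>0$. Its boundary is a geodesic, so its total curvature is $2\pi$. The \emph{flap} is the strip
$$
\cos^2t\,ds^2+dt^2,\qquad0<s<5,\quad|t|<2\delta,
$$
where $(s,t)$ are Fermi coordinates along the great circle $x=0$, with $s=0$ on the equator. Its total curvature is less than $20\delta$. Glue the two along the open arc $|x|<\epsilon/2$ of the equator. This gives an open disk with a smooth metric of positive curvature. Let $M_\epsilon$ be a smooth closed subdisk whose interior contains the compact set
$$
\{y\leq-\epsilon/2\}\;\cup\;\{|x|\leq0.48\,\epsilon,\ |y|\leq\epsilon\}\;\cup\;\{\epsilon/2\leq s\leq4,\ |t|\leq\delta\}.
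$$
Then $\int_{M_\epsilon}K<2\pi+20\delta$. We claim that $M_\epsilon$ has no isometric immersion into $\R^3$ when $\epsilon$ is small. Suppose, towards a contradiction, that such immersions exist for a sequence $\epsilon\to0$.

Consider the arc $|x|\leq0.45\,\epsilon$ of the closed curve $y=-\epsilon$. Its length is $\ell=0.9\,\epsilon\cos\epsilon$, and its end points are at most $\ell/9$ apart. So its total curvature in $\R^3$ exceeds $1$, for otherwise they would be at least $\ell\cos1$ apart. Since its geodesic curvature is $\tan\epsilon$, it contains a point $p$ with $\kappa_1(p)\geq1/\epsilon$, that is, $\kappa_2(p)\leq\epsilon$.

First we show that $e_2(p)$ is asymptotically tangent to the meridian. Take steps of radius $\epsilon/4$ from $p$, starting in a direction with $dy\leq0$. After rescaling by $1/\epsilon$ and passing to a subsequence, any fixed number of steps converges to a segment of a fixed geodesic ray on the flat cylinder of circumference $1$. Since $y$ does not increase along this ray, all the ellipses fit for small $\epsilon$. By $(*)$, the ray is minimizing. So it is parallel to the axis of the cylinder.

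Next consider $\E(p,\delta/2)$. Its minor semi-axis is at most $\epsilon/200$, and its major axis is nearly meridional. So it meets the band $|y|\leq\epsilon$ within $|x|\leq0.48\,\epsilon$. The part below this band maps into the tube by reducing $x$ modulo $\epsilon$, and the part above it lies in the flap. Hence this ellipse fits in $M_\epsilon$. One step northward brings us to a point which converges to $(s,t)=(s_0,0)$, where $s_0:=\delta/(2C_0)$, with direction converging to $\p_s$.

Finally, continue with steps of the fixed radius $s_0/2$ until $s$ exceeds $7/2$. These steps converge to an arc of the geodesic $t=0$, so their ellipses fit. By $(*)$, this arc minimizes length in the strip $\{0<s<4,\ |t|<\delta\}$. But the strip has curvature $1$ and the arc is longer than $\pi$, so it contains conjugate points. This contradiction proves the claim, and completes the proof of Theorem \ref{thm:exist}.
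\end{example}

\subsection{The need for nonlinear forms}

\begin{example}[A doubly covered circle]
Let $M$ be a round cap in $\S^2$ which is smaller than a hemisphere, and $\gamma$ be a circle traversed twice, with the same length as $\p M$. Then $k_n$ is a constant greater than $1$, $\tau_g=0$, and $n$ lies in an open hemisphere. The tensor $k_ng$ satisfies the Codazzi equation, has determinant greater than $K=1$, and has the same flux as $b$. So \eqref{eq:convex} holds for all convex $u$, by \eqref{eq:amgm} and \eqref{eq:div}.

Yet $\gamma$ does not bound $M$. Indeed $q\equiv0$ solves \eqref{eq:codazzi}, so every other solution satisfies \eqref{eq:BN}. By the Bers--Nirenberg representation, a solution with no zeros on $\p M$ has nonnegative degree there. But the principal directions of $b$ are $T$ and $\nu$, so $b$ has degree $-2$.
\end{example}

\end{document}
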